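\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, mathrsfs}
\usepackage[breaklinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{C}^\times}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\into}{\hookrightarrow}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
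\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{stand}{Standing Assumption}

\numberwithin{equation}{section}

\begin{document}

\title{Skew fields of quantized symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all filtered quantizations of a conical symplectic
singularity have the same skew field of fractions, and that all its
filtered Poisson deformations are Poisson birational. In particular, the
quotient ring of a symplectic reflection algebra $H_{t,c}$ is independent
of $c$, and Dunkl operators exist for every finite symplectic group.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $\Gamma$ be a finite group of automorphisms of a complex symplectic
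vector space $V$. Etingof and Ginzburg \cite{EG} attached to $(V,\Gamma)$
the symplectic reflection algebras $H_{t,c}$. Replacing $\Gamma$ by a Lie
algebra leads to the infinitesimal Hecke algebras of \cite{EGG}. These
include the symplectic oscillator algebras of Khare \cite{Kh}, whose
$q$-analogues were studied by Gan, Guay and Khare in \cite{GGK}. That
paper is guided by the analogy between oscillator algebras, symplectic
reflection algebras and enveloping algebras. Here we prove a structure
theorem which applies to all three families.

In the best understood members of these families, the parameter disappears
when one passes to fractions. Conze \cite{Co} showed that every minimal
primitive quotient of a semisimple enveloping algebra has a Weyl skew field
as its ring of fractions. If $V=\mf h\oplus\mf h^*$ with
$\Gamma\subset GL(\mf h)$, then Dunkl operators identify a localization of
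$H_{1,c}$ with an algebra which does not involve $c$; see \cite{EG}. For
wreath products there is a Dunkl representation on a product of projective
lines, due to Etingof, Gan, Ginzburg and Oblomkov \cite{EGGO}. Questions
in the spirit of the Gelfand--Kirillov conjecture \cite{GK} were raised for
symplectic reflection algebras in \cite[\S 17]{EG}, and the basic one is
whether the skew field of the spherical subalgebra depends on $c$.

Each of the constructions just mentioned starts from a cotangent bundle. A
general $\Gamma$ provides none, and to our knowledge no substitute for
Dunkl operators has been available. We show that the skew field never
depends on $c$, and that Dunkl operators always exist. The natural setting
for the proof is the following.

\begin{definition}\label{maindef}
A {\it conical symplectic singularity} is a normal irreducible affine
variety $X$ with a grading $\C[X]=\bigoplus_{i\ge 0}\C[X]_i$,
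$\C[X]_0=\C$, and a symplectic form on $X^{\reg}$ of weight $d>0$ which
extends to a regular $2$-form on a resolution of $X$; cf.\ \cite{Be}.

A {\it filtered quantization} of $X$ is a filtered algebra
$\cA=\bigcup_{i\ge0}\cA_{\le i}$ such that
$[\cA_{\le i},\cA_{\le j}]\subset\cA_{\le i+j-d}$, together with an
isomorphism of graded Poisson algebras $\gr\cA\cong\C[X]$. A {\it filtered
Poisson deformation} is defined in the same way, with $\cA$ a commutative
Poisson algebra and its bracket in place of the commutator.
\end{definition}

Isomorphisms of quantizations or of deformations are required to induce
the identity on $\C[X]$. Such an $\cA$ is a Noetherian domain. The degree
and the symbol $\sigma$ extend to its skew field $\Frac\cA$ by
$$\deg(ab^{-1})=\deg a-\deg b,\qquad
\sigma(ab^{-1})=\sigma(a)/\sigma(b)\in\C(X).$$

\begin{remark}\hfill
\begin{enumerate}
\item The spherical subalgebra of $H_{1,c}$ is a filtered quantization of
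$V^*/\Gamma$, and that of $H_{0,c}$ is a filtered Poisson deformation.
\item Central reductions of semisimple enveloping algebras, and of finite
$W$-algebras, quantize nilpotent cones and their Slodowy slices. By
\cite{LT} this includes central reductions of symplectic oscillator
algebras with nonconstant parameter. The $q$-analogues in \cite{GGK} are
not almost commutative, and we do not treat them.
\item It matters that the center is specialized. Premet \cite{Pr2} proved
that $\Frac U(\mf g)$ itself is in general not a Weyl skew field.
\hfill$\Diamond$
\end{enumerate}
\end{remark}

We prove the following, for an arbitrary conical symplectic singularity $X$
and an arbitrary finite group $\Gamma\subset Sp(V)$.
\begin{itemize}
\item All filtered quantizations of $X$ embed in a single filtered algebra
$\cB$, and each has skew field of fractions $\Frac\cB$.
(Theorem \ref{main})

\item For every $c$, the quotient ring of $H_{1,c}$ is $Q\rtimes\Gamma$,
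where $Q$ is the Weyl skew field of $V$. The elements of $V$ map to Dunkl
operators $x+{}$lower order terms, and the spherical subalgebra has skew
field $Q^\Gamma$. (Theorem \ref{dunkl})

\item If $X$ has a projective symplectic resolution, then $\cB$ can be
taken to be a ring of differential operators. Central reductions of finite
$W$-algebras of all types have Weyl skew fields.
(Theorem \ref{diffops} and Corollary \ref{walg})

\item Every filtered Poisson deformation of $X$ is Poisson birational to
$X$. In particular, every Calogero--Moser space is Poisson birational to
$V^*/\Gamma$. (Theorem \ref{poisson} and Corollary \ref{cm})
\end{itemize}

We rely on the classification of quantizations and deformations by periods,
due to Kaledin--Verbitsky \cite{KV}, Bezrukavnikov--Kaledin \cite{BK},
Namikawa \cite{Na1,Na2} and Losev \cite{Lo1,Lo2}. That theory suggests that
any two quantizations should agree on a small open set. On a typical open
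set, however, this only compares completions, by means of infinite series
which need not be fractions. Our main point is that a terminalization of
$X$ contains an affine open set on which all periods vanish and all weights
are nonnegative. There the series terminate.

For smooth varieties, such an open set is part of the dense
Bia{\l}ynicki-Birula cell \cite{BB}, and its relation to cotangent bundles
is well known; cf.\ \cite[\S 7.1]{Nak}. We borrow the quantization of line
bundles from \cite{BPW}. Earlier positive results on skew fields, obtained
by other methods, include \cite{FMO} for $W$-algebras of type A and
\cite{FHJS} for Coulomb branches.

\smallskip

\noindent {\bf Organization of the paper.}
The results which we quote are stated in \S\ref{speriods}. The open sets
described above are constructed in \S\ref{scharts}. In \S\ref{srigid} we
show that all quantizations agree on such a set, and in \S\ref{sfields} we
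show that restricting to it does not change the skew field. Symplectic
reflection algebras are treated in \S\ref{sdunkl}, and symplectic
resolutions in \S\ref{sresol}. The Poisson versions of these results occupy
\S\ref{sclassical}.

\section{Terminalizations and periods}\label{speriods}

\begin{stand}
Throughout, $X$ is a conical symplectic singularity of positive dimension.
The words {\it weight}, {\it homogeneous} and {\it invariant} refer to the
action of $\Gm$ defined by the grading. \hfill$\Diamond$
\end{stand}

The following facts are due to Birkar--Cascini--Hacon--McKernan \cite{BCHM}
and Namikawa \cite{Na1,Na2,Na3}. See also \cite[\S 2]{Lo2} and
\cite[Chapter 4]{LMM}.

\begin{theorem}\label{term}
There is a projective birational morphism $Y\to X$, with $Y$ normal,
$\Q$-factorial and terminal, such that the form on $X^{\reg}$ extends to a
symplectic form $\omega$ on $Y^{\reg}$. Moreover:
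\begin{enumerate}
\item The action of $\Gm$ lifts to $Y$.
\item $Y$ is Cohen--Macaulay, and its singular locus has codimension at
least $4$. We have $\C[Y]=\C[X]$ and $H^i(Y,\calo)=0$ for $i>0$.
\item The space $\mf P:=H^2(Y^{\reg},\C)$ is spanned by the first Chern
classes of line bundles on $Y$.
\end{enumerate}
\end{theorem}

We fix such a $Y$. For $X=V^*/\Gamma$, part (3) is elementary. In that case
$H^2(X^{\reg},\C)=0$, so $\mf P$ is spanned by the classes of the
exceptional divisors, and these are $\Q$-Cartier.

By part (2) and the vanishing of local cohomology, for every open
$O\subset Y$ and every line bundle $L$ on $O$ we have
\begin{equation}\label{depth}
H^i(O^{\reg},L)=H^i(O,L)\qquad(i=0,1,2).
\end{equation}
Thus $H^1(O^{\reg},\calo)=H^2(O^{\reg},\calo)=0$ if $O=Y$ or if $O$ is
affine.

Let $Z$ be a smooth symplectic variety. A {\it formal quantization} of $Z$
is a sheaf $\cD$ of flat, $\hbar$-adically complete
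$\C[[\hbar]]$-algebras with $\cD/\hbar\cD=\calo_Z$ and
$[a,b]\equiv\hbar\{a,b\}$ modulo $\hbar^2$. Suppose that $\Gm$ acts on $Z$
and that the form has weight $d$. We call $\cD$ {\it graded} if the action
is lifted to $\cD$, with $\hbar$ of weight $d$, and is rational on the
sections of each $\cD/\hbar^n\cD$ over invariant open sets. Graded
$\cD$-modules are defined likewise.

\begin{theorem}[\cite{BK}]\label{bk}
Every formal quantization of $Z$ has a {\rm period} in
$H^2(Z,\C)[[\hbar]]$. Periods commute with pull-back along \'etale
symplectic maps, and in particular with restriction to open subsets. If
$H^1(Z,\calo)=H^2(Z,\calo)=0$, then two formal quantizations with the same
period are isomorphic.
\end{theorem}

We pass from graded sheaves to filtered objects as follows. Let $\cM$ be a
graded locally free $\cD$-module of finite rank, put $M=\cM/\hbar\cM$, and
let $O\subset Z$ be an invariant open set. Assume that $H^1(O,M)=0$ and
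that the weights of $H^0(O,M)$ are bounded below.

The first assumption gives $H^0(O,\cM)/\hbar=H^0(O,M)$. By the second, each
weight space of $H^0(O,\cM)/\hbar^n$ is independent of $n$ for $n\gg0$.
Hence the sum $N$ of the weight spaces of $H^0(O,\cM)$ is a graded free
$\C[\hbar]$-module with $N/\hbar N=H^0(O,M)$. Put
$$\Phi(O,\cM):=N/(\hbar-1)N,$$
and let its $i$-th filtered piece be the image of $\bigoplus_{j\le i}N_j$.
This filtration is exhaustive and bounded below, and
\begin{equation}\label{grphi}
\gr\Phi(O,\cM)=H^0(O,M).
\end{equation}
The construction is functorial in $O$ and $\cM$. Also, $\Phi(O,\cD)$ is a
filtered algebra whenever it is defined, and it acts on $\Phi(O,\cM)$.

\begin{theorem}[{\cite[\S 2]{Lo1}, \cite[\S 3]{Lo2}}]\label{losev}
For each $\lambda\in\mf P$ there is a graded formal quantization
$\cD_\lambda$ of $Y^{\reg}$ with period $\hbar\lambda$. Every filtered
quantization of $X$ is isomorphic to
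$\cA_\lambda:=\Phi(Y^{\reg},\cD_\lambda)$ for some $\lambda$.
\end{theorem}

\section{Positive charts}\label{scharts}

Since $Y$ is normal, every line bundle on it admits a $\Gm$-linearization.
Let $L$ be an ample linearized line bundle, and let $s$ be a nonzero
section of weight $0$. As $Y$ is projective over $X$, the invariant open
set $U=\{s\ne0\}$ is affine, and
\begin{equation}\label{coord}
\C[U]=\bigcup_{n\ge0}s^{-n}H^0(Y,L^n).
\end{equation}

\begin{definition}
An open set $U=\{s\neq0\}$ of this form is a {\it positive chart} if
\begin{enumerate}
\item $\C[U]$ has no negative weights, and
\item the restriction map $\mf P\to H^2(U^{\reg},\C)$ is zero.
\end{enumerate}
\end{definition}

\begin{theorem}\label{charts}
Positive charts exist. If $U$ is a positive chart and $f\in\C[U]$ is a
nonzero function of weight $0$, then $\{f\ne0\}\subset U$ is a positive
chart.
\end{theorem}

We first deal with one line bundle at a time.

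\begin{lemma}\label{onebundle}
Every ample line bundle $L$ on $Y$ has a positive power $L'$ with a
linearization for which
\begin{itemize}
\item[(a)] $H^0(Y,(L')^n)$ has no negative weights for any $n\ge0$, and
\item[(b)] $L'$ has a nonzero section of weight $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Linearize $L$. The ring $\bigoplus_{n\ge0}H^0(Y,L^n)$ is generated over
$\C[X]$ by finitely many nonzero homogeneous sections
$s_j\in H^0(Y,L^{n_j})$ with $n_j\ge1$. Let $w_j$ be the weight of $s_j$,
and number the sections so that $w_1/n_1$ is the least of the ratios
$w_j/n_j$. The weights of $\C[X]$ are nonnegative, so every weight of
$H^0(Y,L^n)$ is at least $nw_1/n_1$. Take $L'=L^{n_1}$, and twist its
linearization by the character which gives $s_1$ weight $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charts}]
Every line bundle is a ratio of two ample ones. By Theorem \ref{term}(3)
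there are therefore ample line bundles $L_1,\dots,L_m$, $m\ge1$, whose
Chern classes span $\mf P$. After replacing them by powers, we may assume
that they satisfy (a) and (b). Choose a nonzero section $s_i$ of $L_i$ of
weight $0$, and put $U_i=\{s_i\ne0\}$. By \eqref{coord}, $\C[U_i]$ has no
negative weights.

Let $s=s_1\cdots s_m$. This is a nonzero section of weight $0$ of the ample
bundle $L_1\otimes\dots\otimes L_m$, and $U=\{s\ne0\}$ is the intersection
of the $U_i$. As $Y$ is separated, $\C[U]$ is generated by the subalgebras
$\C[U_i]$. Hence it has no negative weights. Each $L_i$ is trivialized on
$U$ by $s_i$, so all classes in $\mf P$ restrict to zero. Thus $U$ is a
positive chart.

For the last assertion, use \eqref{coord} to write $f=s'/s^n$ with $s'$ of
weight $0$. Then $\{f\ne0\}=\{ss'\ne0\}$. Its coordinate ring
$\C[U][f^{-1}]$ has no negative weights, and condition (2) passes to open
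subsets.
\end{proof}

\noindent{\bf Example.}
Let $X$ be the nilpotent cone of a semisimple Lie algebra, so that $Y$ is
the cotangent bundle of the flag variety. The cotangent bundle of the big
cell is a positive chart. For this chart, the next two sections recover the
embedding of \cite{Co}. \hfill$\Diamond$

\section{Quantizations I: Rigidity}\label{srigid}

\begin{stand}
From now on, $U=\{s\ne0\}$ is a positive chart, and $s$ is a section of
$L$. \hfill$\Diamond$
\end{stand}

Let $\cD$ be a graded formal quantization of $U^{\reg}$. By \eqref{depth}
and the first condition on $U$, the filtered algebra $\Phi(U^{\reg},\cD)$
is defined. Its associated graded algebra is $\C[U]$, so it is a Noetherian
domain, and it has no nonzero elements of negative degree. We put
$$\cB_\lambda:=\Phi(U^{\reg},\cD_\lambda),\qquad\cB:=\cB_0.$$

\begin{theorem}\label{rigid}
If $\cD$ is a graded formal quantization of $U^{\reg}$ with period zero,
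then there is an isomorphism of filtered algebras
$\Phi(U^{\reg},\cD)\cong\cB$ inducing the identity on $\C[U]$. In
particular, $\cB_\lambda\cong\cB$ for all $\lambda\in\mf P$.
\end{theorem}

Theorem \ref{bk} ignores the grading, so we need the following standard
lemma. We state it for Poisson algebras as well, for use in
\S\ref{sclassical}.

\begin{lemma}\label{equivariant}
Let $B,B'$ be flat, $\hbar$-adically complete $\C[[\hbar]]$-algebras with
$B/\hbar B=B'/\hbar B'=\C[U]$. Suppose that the action of $\Gm$ on $\C[U]$
is lifted to both, with $\hbar$ of weight $d$, and is rational modulo each
power of $\hbar$. If there is an isomorphism $B\to B'$ which is the
identity modulo $\hbar$, then there is an equivariant one. The same holds
for Poisson $\C[[\hbar]]$-algebras whose brackets have weight $-d$.
\end{lemma}

\begin{proof}
Identify $B'$ with $B$, and let $E,E'$ be the derivations which generate
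the two actions. Then $\delta=E'-E$ is a $\C[[\hbar]]$-linear derivation,
and in the Poisson case it is also a derivation of the bracket. Suppose
that $\delta(B)\subset\hbar^jB$; this holds for $j=1$.

Each $B/\hbar^nB$ is a finitely generated algebra. Hence $\delta$ is an
$\hbar$-adically convergent sum $\sum_w\delta_w$ of derivations of the same
kind, with $[E,\delta_w]=w\delta_w$ and $\delta_w(B)\subset\hbar^jB$. Put
$\eta=\sum_{w\ne0}\delta_w/w$. Then $\exp\eta$ is an automorphism of $B$
which is the identity modulo $\hbar^j$, and
$$\exp(\eta)\,E'\exp(-\eta)\equiv E+\delta+[\eta,E]=E+\delta_0
\pmod{\hbar^{j+1}}.$$
On $B/\hbar^{j+1}B$ the operators $E+\delta_0$ and $E$ are diagonalizable
and commute. So $\delta_0$ is diagonalizable there. It is also nilpotent,
hence zero.

After conjugating $E'$ by $\exp\eta$, we may therefore replace $j$ by
$j+1$. The product of the successive automorphisms converges, and it
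conjugates $E'$ to $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By \eqref{depth}, Theorem \ref{bk} applies to $U^{\reg}$. So $\cD$ is
isomorphic to the restriction of $\cD_0$. By Lemma \ref{equivariant}, there
is an equivariant isomorphism
$H^0(U^{\reg},\cD)\cong H^0(U^{\reg},\cD_0)$ which is the identity modulo
$\hbar$. Now take the sum of the weight spaces and put $\hbar=1$.

The restriction of $\cD_\lambda$ to $U^{\reg}$ has period
$\hbar\lambda|_{U^{\reg}}$. This is zero by the second condition on $U$,
which gives the last assertion.
\end{proof}

\section{Quantizations II: Skew fields}\label{sfields}

We come to our main theorem.

\begin{theorem}\label{main}
Let $\cA$ be any filtered quantization of $X$.
\begin{enumerate}
\item There is an embedding of filtered algebras $\cA\into\cB$ whose
associated graded map is the restriction map $\C[X]\into\C[U]$.
\item This embedding induces an isomorphism $\Frac\cA\cong\Frac\cB$.
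\end{enumerate}
Consequently, for any two filtered quantizations $\cA,\cA'$ of $X$, there
is an isomorphism $\Frac\cA\cong\Frac\cA'$ which preserves degrees and
symbols.
\end{theorem}

\begin{remark}
Part (2) does not follow formally from part (1). Give $\C[x,y]$ the
filtration with $\deg x=2$ and $\deg y=1$, and consider the subalgebra
$\C[x,xy+y^2]$. The associated graded inclusion
$\C[x,xy]\subset\C[x,y]$ is birational, but the extension of fraction
fields has degree $2$. \hfill$\Diamond$
\end{remark}

What is missing in this example is a finiteness condition.

\begin{lemma}\label{torsion}
Let $\cA$ be a filtered algebra with $\gr\cA=\C[X]$. Let $P$ be a right
$\cA$-module with a compatible exhaustive filtration which is bounded
below, and give a submodule $P'$ the induced filtration. Suppose that
$\gr P/\gr P'$ is a finitely generated torsion $\C[X]$-module. Then for
each $p\in P$ there is a nonzero $a\in\cA$ with $pa\in P'$.
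\end{lemma}

\begin{proof}
Let $p\in P_{\le i}$. The dimension of $(P/P')_{\le i+j}$ is
$O(j^{\dim X-1})$, whereas that of $\cA_{\le j}$ grows like $j^{\dim X}$.
For large $j$, the linear map $\cA_{\le j}\to(P/P')_{\le i+j}$,
$a\mapsto pa$, has a nonzero kernel.
\end{proof}

To apply this lemma, we exhaust $\cB_\lambda$ by finitely generated
$\cA_\lambda$-modules. These will come from the powers of $L$.

\begin{lemma}\label{bundles}
For every $n$ there is a graded locally free right $\cD_\lambda$-module
$\cL_n$ of rank one on $Y^{\reg}$ with $\cL_n/\hbar\cL_n=L^n$ as linearized
line bundles.
\end{lemma}

\begin{proof}
By Sumihiro's theorem, $Y^{\reg}$ has a finite cover by invariant affine
open sets. After refining it, we may assume that $L^n$ has a homogeneous
generator on each of them. The transition functions $g_{ij}$ are then
homogeneous.

Suppose that they have been lifted to a homogeneous cocycle in
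$(\cD_\lambda/\hbar^m)^\times$. Lift them further to homogeneous sections
of $\cD_\lambda/\hbar^{m+1}$. Then
$g_{ij}g_{jk}g_{ik}^{-1}=1+\hbar^mc_{ijk}$, where $c$ is a homogeneous
\v{C}ech $2$-cocycle with values in $\calo$. Since
$H^2(Y^{\reg},\calo)=0$, it is the coboundary of a cochain of the same
weight. Correcting the $g_{ij}$ by this cochain gives a homogeneous cocycle
modulo $\hbar^{m+1}$. The limit of these cocycles defines $\cL_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{losev} we may assume that $\cA=\cA_\lambda$. Restriction to
$U^{\reg}$ is a filtered homomorphism $\cA_\lambda\to\cB_\lambda$. By
\eqref{grphi} its associated graded map is $\C[X]\into\C[U]$, so it is
injective. Together with Theorem \ref{rigid}, this proves (1).

For (2), we must show that $\cB_\lambda$ lies in the subfield
$\Frac\cA_\lambda$ of $\Frac\cB_\lambda$.

\noindent {\bf Step 1: Construct submodules $P_n\subset\cB_\lambda$.}

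By Serre vanishing and \eqref{depth}, we have $H^1(Y^{\reg},L^n)=0$ for all
large $n$. Fix such an $n$. The $\C[X]$-module $H^0(Y,L^n)$ is finitely
generated, so its weights are bounded below. Hence $\Phi(Y^{\reg},\cL_n)$
is a filtered right $\cA_\lambda$-module with associated graded module
$H^0(Y,L^n)$.

Lift $s^n$ to a global section $\hat s$ of $\cL_n$ of weight $0$. Since
$s^n$ generates $L^n$ on $U$, the section $\hat s$ freely generates $\cL_n$
on $U^{\reg}$. This gives a graded isomorphism of right modules
$\cL_n\cong\cD_\lambda$ on $U^{\reg}$, which takes $\hat s$ to $1$. We
obtain a filtered map of right $\cA_\lambda$-modules
$$\Phi(Y^{\reg},\cL_n)\longrightarrow\cB_\lambda.$$
Its associated graded map is division by $s^n$, which is injective. Thus
its image $P_n$, with the filtration induced from $\cB_\lambda$, satisfies
\begin{equation}\label{grP}
\gr P_n=s^{-n}H^0(Y,L^n).
\end{equation}
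Also $1\in P_n$, so that $\cA_\lambda\subset P_n$.

\noindent {\bf Step 2: Each $P_n$ consists of fractions.}

As $Y\to X$ is proper and birational, \eqref{grP} is a finitely generated
$\C[X]$-module of rank one. Its quotient by $\C[X]$ is therefore torsion.
By Lemma \ref{torsion}, for each $p\in P_n$ there is a nonzero
$a\in\cA_\lambda$ with $pa\in\cA_\lambda$. Hence
$P_n\subset\Frac\cA_\lambda$.

\noindent {\bf Step 3: The $P_n$ span $\cB_\lambda$.}

Let $b\in\cB_\lambda$ be nonzero. By \eqref{coord} and \eqref{grP}, there
are $n$ and $p\in P_n$ with $\sigma(p)=\sigma(b)$. Then $b-p$ is zero or
has smaller degree than $b$. Since $\cB_\lambda$ has no nonzero elements of
negative degree, induction gives $b\in\sum_nP_n$. This proves (2).

Finally, by (1), the degree and the symbol of a fraction are the same
whether they are computed in $\Frac\cA$ or in $\Frac\cB$. The last
assertion follows.
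\end{proof}

\section{Dunkl operators}\label{sdunkl}

Let $(V,\omega)$ be a nonzero symplectic vector space and let
$\Gamma\subset Sp(V)$ be a finite group. A {\it symplectic reflection} is
an element $r\in\Gamma$ such that $1-r$ has rank $2$. Let $\omega_r$ be the
form which equals $\omega$ on $\im(1-r)$ and has radical $\ker(1-r)$. For
$t\in\C$ and a conjugation invariant function $c$ on the symplectic
reflections, $H_{t,c}$ is the quotient of $TV\rtimes\Gamma$ by the
relations
$$[x,y]=t\,\omega(x,y)+\sum_rc(r)\,\omega_r(x,y)\,r\qquad(x,y\in V).$$
It is filtered by $\deg V=1$, $\deg\Gamma=0$. By rescaling, only the cases
$t=1$ and $t=0$ need to be considered. Put
$\ee=|\Gamma|^{-1}\sum_{g\in\Gamma}g$.

Let $R=(SV)^\Gamma$. Then $X=\Spec R$ is a conical symplectic singularity
with $d=2$, by \cite{Be}. By \cite[\S\S 1--2]{EG}, we have
$\gr H_{t,c}=SV\rtimes\Gamma$, the algebra $\ee H_{1,c}\ee$ is a filtered
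quantization of $X$, and $\ee H_{0,c}\ee$ is a filtered Poisson
deformation. (These results are stated there for indecomposable pairs
$(V,\Gamma)$. The general case follows by passing to the subgroup generated
by the symplectic reflections, which splits into indecomposable factors.)

Let $W$ be the Weyl algebra of $V$, so that $H_{1,0}=W\rtimes\Gamma$, and
let $Q=\Frac W$. The degree of an element of $Q\rtimes\Gamma$ is the
largest degree of its coefficients.

\begin{theorem}\label{dunkl}
For every $c$, the following hold.
\begin{enumerate}
\item $\Frac(\ee H_{1,c}\ee)\cong Q^\Gamma$.
\item There is an injective homomorphism
$\Theta_c:H_{1,c}\to Q\rtimes\Gamma$ such that
$$\Theta_c(g)=g\quad(g\in\Gamma),\qquad
\deg(\Theta_c(x)-x)<1\quad(x\in V).$$
It identifies $Q\rtimes\Gamma$ with the classical ring of quotients of
$H_{1,c}$.
\end{enumerate}
\end{theorem}

For the proof, we realize $H_{1,c}$ by matrices over
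$D_c:=\Frac(\ee H_{1,c}\ee)$. For each irreducible representation $\tau$ of
$\Gamma$, choose a maximal $R$-linearly independent set of homogeneous
elements of $\Hom_\Gamma(\tau,SV)$. Let $M\subset SV$ be the sum of all
their images. This is a graded $\Gamma$-submodule, and $M\otimes R\to SV$
is injective with torsion cokernel. Fix a homogeneous basis
$m_1,\dots,m_N$ of $M$, with degrees $n_1,\dots,n_N$. The action on
$SV\otimes_R\C(X)$ defines an injective homomorphism
$$\bar\rho:SV\rtimes\Gamma\longrightarrow\Mat_N(\C(X)).$$

The {\it degree} of a nonzero matrix $(a_{kl})$ over $D_c$ is
$\max(\deg a_{kl}+n_k-n_l)$. Its {\it leading matrix} has entry
$\sigma(a_{kl})$ where this maximum is attained, and entry $0$ elsewhere.

\begin{lemma}\label{matrices}
There is a homomorphism $\rho_c:H_{1,c}\to\Mat_N(D_c)$ with the following
properties.
\begin{enumerate}
\item For $g\in\Gamma$, $\rho_c(g)$ is the matrix of $g$ on $M$.
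\item For $h\ne0$, $\rho_c(h)$ has degree $\deg h$ and leading matrix
$\bar\rho(\sigma(h))$.
\item $\rho_c$ identifies $\Mat_N(D_c)$ with the classical ring of
quotients of $H_{1,c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H=H_{1,c}$ and $A=\ee H\ee$. The bimodule $H\ee$ has associated
graded module $SV$. Let $\hat m_k\in H\ee$ be the symmetrization of $m_k$,
multiplied on the right by $\ee$. The map $m_k\mapsto\hat m_k$ is
$\Gamma$-equivariant.

The symbols $m_k$ are linearly independent over $R$. Hence
$P'=\sum_k\hat m_kA$ is free over $A$, and
$$\deg\Big(\sum_k\hat m_ka_k\Big)=\max_k\,(n_k+\deg a_k),\qquad
\gr P'=M\otimes R.$$
By Lemma \ref{torsion}, the $\hat m_k$ form a basis of $H\ee\otimes_AD_c$.
Let $\rho_c(h)$ be the matrix of left multiplication by $h$ in this basis.
Then (1) is clear.

For (2), choose a nonzero $a\in A$ such that
$h\hat m_la=\sum_k\hat m_ka_{kl}$ with all $a_{kl}\in A$. Then
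$\rho_c(h)_{kl}=a_{kl}a^{-1}$, and the formula above gives
$n_k+\deg a_{kl}\le\deg h+n_l+\deg a$. Comparing the terms of degree
$\deg h+n_l+\deg a$ shows that the part of $\rho_c(h)$ of degree $\deg h$
is $\bar\rho(\sigma(h))$. This is nonzero, as $\bar\rho$ is injective.

For (3), note that $H$ is prime and Noetherian, because $\gr H$ is. Its
quotient ring $T$ is simple Artinian, and $\ee T\ee=D_c$; see
\cite[Chapters 2--3]{MR}. Thus $T\ee$ is a simple left $T$-module and
$T=\End_{D_c}(T\ee)$. The subspace $H\ee\cdot D_c\subset T\ee$ is finite
dimensional over $D_c$. Regular elements of $H$ act on it injectively,
hence bijectively. So it is a $T$-submodule, and it equals $T\ee$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dunkl}]
First take $c=0$, so that $\ee H_{1,0}\ee=W^\Gamma$. The subspace
$W\cdot D_0\subset Q$ is finite dimensional over $D_0$ and stable under
left multiplication by $W$. It is therefore stable under the inverses of
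nonzero elements of $W$, and so it equals $Q$. Hence every element of
$Q\rtimes\Gamma$ has the form $ha^{-1}$ with $h\in W\rtimes\Gamma$ and
$0\ne a\in W^\Gamma$. It follows that $D_0=Q^\Gamma$, and that
$Q\rtimes\Gamma$ is the quotient ring of $H_{1,0}$.

By Lemma \ref{matrices}(3), $\rho_0$ extends to an isomorphism
$Q\rtimes\Gamma\cong\Mat_N(D_0)$. This extension preserves degrees. Indeed,
$\rho_0$ preserves the degrees of $h$ and $a$, and the leading matrix of
$\rho_0(a)$ is the nonzero scalar $\sigma(a)$.

Now let $c$ be arbitrary. Theorem \ref{main} gives an isomorphism
$\varphi:D_c\to D_0$ which preserves degrees and symbols. This proves (1).
Apply $\varphi$ to matrices entrywise, and put
$$\Theta_c=\rho_0^{-1}\circ\varphi\circ\rho_c.$$
By Lemma \ref{matrices}(1), $\Theta_c$ fixes $\Gamma$. For nonzero
$x\in V$, the matrices $\varphi(\rho_c(x))$ and $\rho_0(x)$ have degree $1$
and the same leading matrix, by Lemma \ref{matrices}(2). Thus
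$\Theta_c(x)-x$ has degree less than $1$. The remaining assertions follow
from Lemma \ref{matrices}(3).
\end{proof}

\begin{remark}
The proof does not give a closed formula for $\Theta_c(x)$. Nor do we
decide for which $\Gamma$ the skew field $Q^\Gamma$ is itself a Weyl skew
field. Theorem \ref{dunkl} reduces the Gelfand--Kirillov problem for all
the algebras $\ee H_{1,c}\ee$ to that one question, which does not involve
$c$. \hfill$\Diamond$
\end{remark}

\section{Symplectic resolutions}\label{sresol}

We now identify $\cB$ when $Y$ is smooth, and slightly more generally.
Since $\C[U]$ has no negative weights, the fixed locus of $U$ is the
irreducible variety $F^\circ=\Spec\C[U]_0$. The projection $U\to F^\circ$
sends a point $y$ to $\lim_{z\to0}z\cdot y$. Let $F$ be the closure of
$F^\circ$ in $Y$. It is swept out by the limits of general points of $Y$,
so it does not depend on $U$. By Theorem \ref{charts} we may replace
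$F^\circ$ by any nonempty principal open subset and $U$ by its preimage. We
call this {\it shrinking} $U$.

\begin{theorem}\label{diffops}
Suppose that $Y$ is smooth at a general point of $F$, and put
$k=\frac12\dim X-\dim F$. After shrinking $U$, the algebra $\cB$ is the
ring of differential operators $\Diff(F^\circ\times\Aff^k)$. Hence
$$\Frac\cA\cong\Frac\Diff(F^\circ\times\Aff^k)$$
for every filtered quantization $\cA$ of $X$. If $F\times\Aff^k$ is
rational, then $\Frac\cA$ is a Weyl skew field.
\end{theorem}

The proof uses a graded form of the Darboux--Weinstein theorem.

\begin{lemma}\label{darboux}
After shrinking $U$, there is an equivariant symplectic isomorphism
$U\cong T^*(F^\circ\times\Aff^k)$. Here $\Gm$ acts trivially on $F^\circ$
and linearly on $\Aff^k$, and the canonical form has weight $d$.
\end{lemma}

\begin{proof}
Shrink $U$ so that it is smooth along $F^\circ$. The singular locus is
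closed and invariant, so $U$ is then smooth, and so is $F^\circ$. Let
$I\subset\C[U]$ be the ideal spanned by the elements of positive weight.
The $\C[F^\circ]$-module $I/I^2$ is projective. A graded splitting of
$I\to I/I^2$ gives a map from the symmetric algebra of $I/I^2$ to $\C[U]$.
It is surjective by induction on the weight, and injective by a comparison
of dimensions. Thus $U$ is the total space of the normal bundle
$\bigoplus_{w\ge1}N_w$ of $F^\circ$, where $w$ denotes the weight.

Along $F^\circ$, the form $\omega$ pairs the tangent vectors of weight $w$
perfectly with those of weight $d-w$. Hence $N_d=T^*F^\circ$, we have
$N_w=0$ for $w>d$, and $\bigoplus_{0<w<d}N_w$ is a graded symplectic vector
bundle of rank $2k$. After shrinking, this last bundle has a homogeneous
symplectic basis. We obtain an equivariant identification
$U=T^*(F^\circ\times\Aff^k)$ under which $\omega$ agrees with the canonical
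form $\omega_0$ at all points of $F^\circ$.

It remains to apply Moser's argument. Let $\xi$ be the vector field
generating the action, and put
$$\beta=d^{-1}\iota_\xi(\omega-\omega_0),\qquad
\omega_u=\omega_0+u(\omega-\omega_0).$$
Then $\dd\beta=\omega-\omega_0$. Also $\beta\in I^2\Omega^1_U$, since both
$\xi$ and $\omega-\omega_0$ vanish on $F^\circ$. The ratio of the top
exterior powers of $\omega_u$ and $\omega_0$ has weight $0$ and equals $1$
on $F^\circ$, so it equals $1$ everywhere. Therefore the equation
$\iota_{v_u}\omega_u=-\beta$ defines a vector field $v_u$ of weight $0$
which is polynomial in $u$. It satisfies $v_u(I^j)\subset I^{j+1}$ for all
$j\ge0$.

The ideal $I^j$ has no nonzero elements of weight less than $j$. So Picard
iteration for the flow of $v_u$ terminates on each weight space of $\C[U]$.
The flow is thus a polynomial family of equivariant automorphisms $\psi_u$
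of $U$. The derivative of $\psi_u^*\omega_u$ is
$\psi_u^*(\dd\iota_{v_u}\omega_u+\dd\beta)=0$, and hence
$\psi_1^*\omega=\omega_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diffops}]
Apply Lemma \ref{darboux}, and shrink further so that $F^\circ$ has an
\'etale map to an affine space. Let $\cD$ be the graded formal quantization
of $U=T^*(F^\circ\times\Aff^k)$ given by differential operators. Then
$\Phi(U,\cD)=\Diff(F^\circ\times\Aff^k)$. Moreover, $\cD$ is the \'etale
pull-back of the corresponding quantization of an affine space, so its
period is zero by Theorem \ref{bk}. Now apply Theorems \ref{rigid} and
\ref{main}. For the last assertion, recall that the skew field of
differential operators on a smooth affine variety depends only on its
function field.
\end{proof}

\begin{corollary}
Suppose that $Y$ is smooth, and that it carries an action of a torus which
commutes with $\Gm$ and has finitely many fixed points. Then the skew field
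of every filtered quantization of $X$ is a Weyl skew field.
\end{corollary}

\begin{proof}
The variety $F$ is a component of the fixed locus of $\Gm$. So it is smooth,
projective and stable under the torus. By \cite{BB} it has a dense cell
isomorphic to an affine space.
\end{proof}

No such torus is needed for Slodowy slices. Let $(e,h,f)$ be an
$\mf{sl}_2$-triple in a semisimple Lie algebra $\mf g$, with $e$ not
regular. Let $\mathcal W_\chi$ be the quotient of the finite $W$-algebra
$U(\mf g,e)$ by the ideal generated by the kernel of a central character
$\chi$. By \cite{Pr1}, this is a filtered quantization of the intersection
$X$ of the slice $e+\mf g^f$ with the nilpotent cone.

\begin{corollary}\label{walg}
For all $\mf g$, $e$ and $\chi$, the skew field $\Frac\mathcal W_\chi$ is a
Weyl skew field.
\end{corollary}

\begin{proof}
Take $Y=\{(x,\mf b):x\in X\cap\mf b\}$, where $\mf b$ runs over the Borel
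subalgebras. This is the Springer resolution of $X$. If $\gamma$ is the
cocharacter of the adjoint group defined by $h$, then the action is
$$z\cdot(x,\mf b)=(z^2\gamma(z)^{-1}x,\ \gamma(z)^{-1}\mf b).$$
Grade $\mf g$ by the eigenvalues of $h$. Let $\mathscr F$ be the variety of
Borel subalgebras of $\mf g$ contained in $\mf g_{\ge0}$; it is isomorphic
to the flag variety of $\mf g_0$. Every member of $\mathscr F$ contains $e$
and is fixed by $\gamma$.

Let $N^-$ be the unipotent group with Lie algebra $\mf g_{<0}$. The points
$(x,\mf b)\in Y$ with $\mf b\in N^-\cdot\mathscr F$ form an open set which
contains $\{e\}\times\mathscr F$. As $z\to0$, the points of this open set
tend to $\{e\}\times\mathscr F$. Hence $F\cong\mathscr F$, which is
rational, and Theorem \ref{diffops} applies.
\end{proof}

\noindent{\bf Example.}
Consider an infinitesimal Hecke algebra of $\mf{sp}_{2n}$ with nonconstant
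parameter. By \cite{LT}, its central reductions are algebras
$\mathcal W_\chi$, for $\mf g=\mf{sp}_{2n+2m}$ with $m\ge1$ and $e$ of
Jordan type $(2m,1^{2n})$. Here $\dim X=2n(n+1)$, so their skew field is
that of the Weyl algebra of rank $n(n+1)$. For $n=1$ these are the central
reductions of the symplectic oscillator algebras $H_f$, with $f$
nonconstant, which occur as classical limits in \cite{GGK}.
\hfill$\Diamond$

\section{Classical limit}\label{sclassical}

For Poisson deformations, the role of $\cB$ is played by $\C[U]$ itself.

\begin{theorem}\label{poisson}
Let $\cA$ be a filtered Poisson deformation of $X$. There is an embedding
of filtered Poisson algebras $\cA\into\C[U]$ whose associated graded map is
the restriction map $\C[X]\into\C[U]$. It induces an isomorphism of Poisson
fields $\Frac\cA\cong\C(X)$, which preserves degrees and symbols.
\end{theorem}

We recall the commutative versions of Theorems \ref{bk} and \ref{losev}. A
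{\it formal Poisson deformation} of a smooth symplectic variety $Z$ is a
sheaf of flat, complete Poisson $\C[[\hbar]]$-algebras which reduces to
$\calo_Z$ modulo $\hbar$. It is {\it graded} if the action of $\Gm$ is
lifted as in \S\ref{speriods}, with the bracket of weight $-d$. Its
{\it period} is the class of the relative symplectic form, regarded as an
element of $H^2(Z,\C)[[\hbar]]$ by means of the Gauss--Manin connection.
Periods commute with restriction to open subsets. We use two facts.
\begin{itemize}
\item[(a)] If $H^1(Z,\calo)=H^2(Z,\calo)=0$, then a formal Poisson
deformation with the same period as $\calo_Z[[\hbar]]$ is isomorphic to
$\calo_Z[[\hbar]]$; see \cite{KV}.
\item[(b)] Every filtered Poisson deformation of $X$ is isomorphic to
$\Phi(Y^{\reg},\calo_\lambda)$, where $\calo_\lambda$ is a graded formal
Poisson deformation of $Y^{\reg}$ with period $\hbar\lambda$ for some
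$\lambda\in\mf P$; see \cite{Na2} and \cite[\S 2]{Lo2}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{poisson}]
By (b), we may take $\cA=\Phi(Y^{\reg},\calo_\lambda)$. The restriction of
$\calo_\lambda$ to $U^{\reg}$ has period zero. So does the trivial
deformation, because a closed form of nonzero weight is exact. By
\eqref{depth} and (a), the two are isomorphic. By Lemma \ref{equivariant},
their algebras of global sections are equivariantly isomorphic. Hence
$\Phi(U^{\reg},\calo_\lambda)\cong\C[U]$ as filtered Poisson algebras, by
an isomorphism which induces the identity on associated graded algebras.
Restriction to $U^{\reg}$ now gives the required embedding.

Lemmas \ref{torsion} and \ref{bundles}, and Steps 1--3 in the proof of
Theorem \ref{main}, make no use of the commutator. They apply with
$\calo_\lambda$ in place of $\cD_\lambda$, and give
$\Frac\cA=\Frac\C[U]=\C(X)$.
\end{proof}

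Recall from \cite{EG} that the center of $H_{0,c}$ is isomorphic to
$\ee H_{0,c}\ee$ as a Poisson algebra. Its spectrum is the
{\it Calogero--Moser space} of $(V,\Gamma,c)$.

\begin{corollary}\label{cm}
Let $\Gamma\subset Sp(V)$ be a finite group, and let $c$ be arbitrary.
\begin{enumerate}
\item The Calogero--Moser space is Poisson birational to $V^*/\Gamma$. In
particular it is unirational, and it is rational if and only if
$V^*/\Gamma$ is.
\item Theorem \ref{dunkl} holds for $H_{0,c}$, with $Q$ replaced by
$\Frac SV$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is Theorem \ref{poisson} for $\cA=\ee H_{0,c}\ee$. For part (2),
the proofs of Lemma \ref{matrices} and Theorem \ref{dunkl} apply with $SV$
in place of $W$. The isomorphism $\varphi$ is now supplied by Theorem
\ref{poisson}.
\end{proof}

\end{document}
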